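\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bn}{\mathbf n}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
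\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\title[MHD equilibria with current sheets]{Existence of magnetohydrodynamic equilibria with current sheets and nested flux surfaces in three-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ideal magnetohydrodynamic equilibria in a prescribed solid torus without symmetry. Loizu, Hudson, Bhattacharjee, Lazerson and Helander proposed that nested flux surfaces and a smooth pressure profile can coexist in such a domain if the rotational transform jumps across the resonances. We prove that equilibria of this kind exist. Take any step profile of rotational transform with finitely many jumps and Diophantine values in $(-1,1)$, and any smooth pressure profile with negative derivative, scaled to be small. Then every smooth domain close to a thin round torus carries an equilibrium with exactly these profiles. More generally, in any solid torus, a strictly stable equilibrium with a Diophantine step profile persists under all small deformations of the boundary.

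The current sheets are characteristic free boundaries, and the interior energy degenerates along the magnetic field. The jump of the transform makes the fields on the two sides of a sheet non-parallel. This restores the ellipticity of the front symbol and allows both fields to be straightened by one continuous change of variables. We obtain tame estimates in anisotropic spaces, up to the sheets and through the magnetic axis, and conclude by a Nash--Moser iteration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A current sheet is a surface in a perfectly conducting plasma to which the magnetic field is tangent and across which it jumps. Such sheets are expected to form when a toroidal plasma with nested magnetic surfaces loses its symmetry, as in a stellarator or a perturbed tokamak.

In this paper we consider the equilibrium equations of ideal magnetohydrodynamics (MHD) in a given solid torus $\Omega\subset\R^3$:
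\begin{equation}\label{MHS}
\begin{cases}
\Div(B\otimes B)=\nabla\big(P+\frac12|B|^2\big),\quad \Div B=0&\text{in }\Omega,\\
B\text{ is tangent to }\p\Omega,
\end{cases}
\end{equation}
where $B$ is the magnetic field and $P$ the pressure. Derivatives are taken in the sense of distributions. Where the solution is smooth, the first equation reads $\curl B\times B=\nabla P$. Across a current sheet it says that the total pressure $P+\frac12|B|^2$ is continuous. The same system describes steady incompressible Euler flows with vortex sheets.

The classical boundary value problem, due to Kruskal--Kulsrud \cite{KK}, asks for a solution tangent to a family of nested tori that fill $\Omega$. The pressure and the rotational transform $\iota$ (the winding ratio of the field lines) are prescribed as functions of the enclosed flux.

\subsection{History Review}
Without symmetry, force balance imposes solvability conditions on every torus where $\iota$ is rational. This led Grad \cite{Grad} to doubt that a general class of smooth equilibria exists. Lortz \cite{Lortz} found equilibria with a plane of symmetry and $\iota=0$, and Weitzner \cite{Weitzner} constructed formal non-symmetric expansions. Smooth counterexamples to Grad's conjecture were obtained recently by G\'omez-Serrano--Liehr--Taylor \cite{GLT} and Landreman \cite{Landreman}. Further examples have trivial symmetry group \cite{dLS} or arbitrary knot type \cite{EPP}. In these counterexamples the domain is constructed together with the solution.

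A second line of work admits current sheets. Bruno--Laurence \cite{BL} proved the existence of stepped-pressure equilibria in nearly axisymmetric tori. Enciso--Luque--Peralta-Salas \cite{ELP} extended this to tori far from symmetry. They add layers outward from a given core, so that the outer boundary and the profiles are outputs of the construction. In both papers the pressure is constant between the sheets, and a nonconstant pressure must therefore be discontinuous.

In 2015, Loizu--Hudson--Bhattacharjee--Lazerson--Helander \cite{Loizu} proposed to keep the nested surfaces and a smooth pressure profile, and to let the rotational transform jump across the resonant values. They supported the proposal by linear analysis and nonlinear computations for a perturbed screw pinch. Hudson--Kraus \cite{HK} compared the various classes of equilibria and introduced a related model that contains ideal layers with irrational transform. To our knowledge, no existence theorem has been available for the class proposed in \cite{Loizu} in a non-symmetric torus.

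We prove such a theorem, with the boundary and both profiles prescribed (Theorems \ref{thm1} and \ref{thm2}). A general deformation of the boundary excites all Fourier modes, so the transform should avoid every rational number. If it has finitely many jumps and is continuous between them, it must then be a step function. We treat step functions with Diophantine values, which is a condition of full measure.

\subsection{Classical Challenges and Resolutions}
The linearized equations contain derivatives along $B$, whose inversion produces small divisors. In a layer of constant Diophantine transform, and in coordinates where the field lines are straight, the inversion costs a fixed number of angular derivatives. We take these coordinates as the unknown. The topology of the field and the profiles are then built in. The linearization about an approximate solution is a symmetric operator up to a quadratic error, as in the conjugacy problems of Moser \cite{Moser} and Zehnder \cite{Zehnder} and in Alinhac's use of the good unknown \cite{Alinhac}. Its quadratic form is that of the energy principle \cite{BFKK}. It can control the perturbed field and the displacement across the flux surfaces in $L^2$, but it does not control the full displacement.

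\subsection{New Challenges from the Current Sheets and Resolutions}

\subsubsection{Ellipticity from the jump of the transform}
On either side of a sheet, the energy controls the derivative of the front along the field on that side. The symbol of this derivative vanishes along a line in frequency space. Moreover, the displacements on the two sides are coupled through a condition with variable coefficients, and multiplication by these coefficients mixes nearly resonant frequencies with the others.

We resolve this with the idea of Chen--Huang--Wang--Yuan \cite{CHWY}. For three-dimensional elastic vortex sheets, they observed that non-parallel rows of the deformation gradient make a degenerate front symbol elliptic, so that the front gains a derivative. Non-parallel magnetic fields were used earlier for time-dependent current-vortex sheets by Trakhinin \cite{Trakhinin} and Chen--Wang \cite{CW}. In our static problem, the jump of $\iota$ supplies two non-parallel tangent fields $L^\pm$ on each sheet. We use them in two ways.
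\begin{itemize}
\item The pair $(L^+\cdot\nabla,L^-\cdot\nabla)$ is elliptic. Hence the energy controls the front in $H^{1/2}$ with no loss from small divisors (Lemma \ref{lem.front}). The front can then be lifted into the layers, which reduces the problem to a fixed Hilbert space invariant under angular translations.
\item The fields $L^\pm$ span the tangent plane. Hence any slip between adjacent layers can be removed by sliding along field lines (Lemma \ref{lem.slip}). One continuous map therefore straightens the field on both sides at every step of the iteration.
\end{itemize}

\subsubsection{Regularity across the flux surfaces}
Normal derivatives come from a div-curl system. Its source loses angular derivatives, which we accommodate with an anisotropic scale of spaces. The source also contains the surface average of the parallel current, for which there is no equation. We show that the constraint of fixed rotational transform makes up for the missing equation, also on the magnetic axis (Lemma \ref{lem.divcurl}).

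\medskip
Section \ref{sec.form} contains the formulation and the main results. Section \ref{sec.lin} derives the effective linear problem and the front estimate, and Section \ref{sec.wp} solves that problem. Section \ref{sec.app} constructs stable approximate solutions in a thin torus. Section \ref{sec.NM} carries out the iteration and proves the theorems.

\section{Formulation, Notations and Main Results}\label{sec.form}

\subsection{Statement of the Current Sheet Problem}
Let $\T=\R/2\pi\Z$ and
\[
M=\{x=(z,x_3)\in\R^2\times\T:\ |z|\le1\},\qquad z=(x_1,x_2)=(r\cos\theta,r\sin\theta).
\]
Set $s=r^2/2$ and $\Theta=(-x_2,x_1,0)$. A prime denotes $\mathrm d/\mathrm ds$. Vector calculus on $M$ refers to the flat metric, and $b_\perp=(b_1,b_2)$.

Fix $N\ge1$ and $0=r_0<r_1<\dots<r_{N+1}=1$. The layers are $M_j=\{r_j\le r\le r_{j+1}\}$ for $0\le j\le N$. The sheets are $\Gamma_j=\{r=r_j\}$ for $1\le j\le N$, and $\Gamma$ is their union, with measure $\mathrm d\theta\,\mathrm dx_3$. We write $[f]=f^+-f^-$ for the outer trace minus the inner trace on $\Gamma$. \emph{Piecewise smooth} means smooth on each closed layer. All derivatives and norms are taken layer by layer.

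The pressure profile $p$ is a smooth function of $s$ on each closed layer. The transform $\iota$ equals a constant $\iota_j$ on $M_j$. Throughout the paper we assume that, for some $\gamma>0$ and some integer $\tau\ge1$,
\begin{gather}
|n+m\iota_j|\ge\gamma(|m|+|n|)^{-\tau}\qquad\text{for }(m,n)\in\Z^2\setminus\{0\},\quad 0\le j\le N,\label{dioph}\\
\iota_j\ne\iota_{j-1}\qquad\text{for }1\le j\le N.\label{nonpara}
\end{gather}
Define
\[
L=e_3+\iota\Theta,\qquad \nabla\alpha=r^{-2}\Theta-\iota e_3,\qquad\text{so that}\qquad L=\nabla s\times\nabla\alpha,\quad \Theta\times L=\nabla s .
\]
Condition \eqref{nonpara} says that $L^+\times L^-\neq0$ on $\Gamma$.

The group $\T^2$ acts on functions and tensor fields by rotations in $\theta$ and translations in $x_3$. Its generators $T=(T_1,T_2)$ are the Lie derivatives along $\Theta$ and $e_3$. On the Fourier mode $(m,n)$ they act as $im$ and $in$. We write $\av f$ for the average over the group, and call $f$ \emph{invariant} if $f=\av f$. The Lie derivative along $L$ is $D_L=T_2+\iota T_1$. We let $D_L^{-1}$ be its inverse on the nonzero modes, and zero on the mode $(0,0)$. These operators commute with $\nabla$, $\curl$, $\Div$, and products with invariant fields.

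A map $X$ from $M$ onto a smooth compact solid torus is \emph{admissible} if it is a piecewise smooth homeomorphism with positive Jacobian on each closed layer. Let $h$ be the pull-back of the metric by $X$, and set
\[
J=\sqrt{\det h},\qquad G=h/J,\qquad H=GL,\qquad \Pi=p+\frac{H\cdot L}{2J}.
\]
For an admissible $X:M\to\overline\Omega\subset\R^3$ we define
\begin{equation}\label{BP}
B\circ X=J^{-1}DX\,L,\qquad P\circ X=p .
\end{equation}
The field $B$ is divergence free, nowhere zero, and tangent to the nested tori $X(\{s=\text{const}\})$. The torus with label $s$ encloses the flux $2\pi s$ and has rotational transform $\iota$. The covector $H$ is the pull-back of $B$, and $\Pi$ is the pull-back of the total pressure. Thus $(B,P)$ solves \eqref{MHS} if and only if
\begin{equation}\label{EQ}
f:=\curl H\times L-J\nabla p=0\quad\text{in each }M_j,\qquad f_\Gamma:=[\Pi]=0\quad\text{on }\Gamma.
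\end{equation}
In that case we call $X$ an \emph{equilibrium in $\Omega$ with profiles $(p,\iota)$}. By \eqref{nonpara}, $B^+\times B^-\ne0$ at every point of $X(\Gamma)$, so each of these $N$ surfaces carries a nonzero surface current.

\subsection{Main Results and Discussion}
Whether or not \eqref{EQ} holds, define
\begin{equation}\label{coef}
\begin{gathered}
\lambda=\av{(\curl H)_3},\qquad V=\av J,\qquad \eta=Ve_3+\nabla D_L^{-1}J,\\
\bn=\frac{h^{-1}\nabla s}{\nabla s\cdot h^{-1}\nabla s}\quad(r>0),\qquad \fr=\big[J^{-1}\bn\cdot\nabla\Pi\big].
\end{gathered}
\end{equation}
Note that $\eta\cdot L=J$ and $\curl\eta=-V'\Theta$. For a piecewise smooth field $A$ with $A\cdot L=0$ we always write
\[
b=\curl A,\qquad u=A\cdot\Theta .
\]
If $A=L\times w$ for a displacement $w$, then $u=w\cdot\nabla s$. Let $\cV_h$ be the space of such fields with $u=0$ on $\p M$ and $[Ju]=0$ on $\Gamma$. The \emph{front} is $\psi=Ju|_\Gamma$. For $A,\tilde A\in\cV_h$ put
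\begin{equation}\label{form}
\fa_h(A,\tilde A)=\int_M\Big\{Gb\cdot\tilde b-\lambda\tilde A\cdot b+p'\eta\cdot(u\tilde b+\tilde ub)+p'V'u\tilde u\Big\}+\int_\Gamma\fr\,\psi\tilde\psi .
\end{equation}
From now on $\|\cdot\|$ is the $L^2$ norm.

\begin{definition}
The metric $h$, or the map that defines it, is \emph{strictly stable} if for some $\kappa>0$,
\begin{equation}\label{stable}
\fa_h(A,A)\ge\kappa\big(\|b\|^2+\|u\|^2\big)\qquad\text{for all }A\in\cV_h.
\end{equation}
\end{definition}

At an equilibrium, $\fa_h$ is the quadratic form of the linearized force; see Section \ref{sec.eff}. It is the functional of \cite{BFKK} without the nonnegative term due to plasma compression.

\begin{theorem}[Persistence]\label{thm1}
Assume \eqref{dioph}--\eqref{nonpara}. Let $X_0$ be a strictly stable equilibrium with profiles $(p,\iota)$ in a smooth solid torus $\Omega_0\subset\R^3$. Then there are $k_0\in\mathbb N$ and $\delta>0$ with the following property. For every smooth map $\Phi:\R^3\to\R^3$ with $\|\Phi-\mathrm{id}\|_{C^{k_0}}\le\delta$, the domain $\Phi(\Omega_0)$ carries a strictly stable equilibrium $X$ with the same profiles. Moreover, $X\to X_0$ in $C^1$ on each layer as $\|\Phi-\mathrm{id}\|_{C^{k_0}}\to0$.
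\end{theorem}

Let $\Omega_\eps$ be the round solid torus with major radius $1$ and minor radius $\eps$.

\begin{theorem}[Existence]\label{thm2}
Let $N\ge1$ and the radii $r_j$ be arbitrary. Let $\iota_0,\dots,\iota_N\in(-1,1)$ satisfy \eqref{dioph}--\eqref{nonpara}, and let $p_*$ be a profile with $p_*'<0$ on each closed layer. There is $\beta_0>0$ such that, for every $\beta\in(0,\beta_0]$ and all sufficiently small $\eps>0$, the torus $\Omega_\eps$ carries a strictly stable equilibrium with profiles $(\beta\eps^{-2}p_*,\iota)$. The same holds for every domain $\Phi(\Omega_\eps)$ with $\Phi$ smooth and sufficiently close to the identity in $C^{k_0}$.
\end{theorem}

\begin{remark}
Take $p_*$ smooth on $[0,\frac12]$, with $p_*'<0$ and $p_*(\frac12)=0$. Theorem \ref{thm2} then gives equilibria of the class proposed in \cite{Loizu}, in an open set of domains. The pressure $P$ is Lipschitz and piecewise smooth. It decreases strictly from the magnetic axis to the wall, and its level sets are the flux surfaces. The field lines are dense on every flux surface. The step function $\iota$ can approximate any continuous profile with values in $(-1,1)$ uniformly. Since $|B|\sim\eps^{-2}$, the ratio $P/|B|^2$ is of order $\beta\eps^2$. Both theorems also allow the pressure to jump at the sheets.
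\end{remark}

\begin{remark}
Theorem \ref{thm1} assumes neither symmetry nor thinness of $\Omega_0$. The thresholds in both theorems depend on the step profile. We make no claim about the limit $N\to\infty$ or about shear inside a layer.
\end{remark}

\subsection{Functional Spaces}
Let $\Lambda$ multiply the mode $(m,n)$ by $1+|m|+|n|$, and set $d=\tau+1$. For integers $k\ge0$ define
\[
\|f\|_k=\|f\|_{H^k}+\|\Lambda^{dk}f\|\quad\text{on }M,\qquad \|f\|_k=\|\Lambda^{dk}f\|_{L^2(\Gamma)}\quad\text{on }\Gamma .
\]
We define $H^k$ with the full tensors $\nabla^if$, $i\le k$, so that distinct modes are orthogonal in $H^k$. We also set $|f|_k=\max_{|a|\le k}\|T^af\|_{L^\infty}$.

\begin{lemma}\label{lem.calc}
\begin{enumerate}
\item[\rm(a)] For $0\le i\le k$ and $k\ge1$,
\begin{equation}\label{mixed}
\|\Lambda^{di}f\|_{H^{k-i}}\le C\|f\|_{H^k}^{1-i/k}\|\Lambda^{dk}f\|^{i/k}.
\end{equation}
The operators $\nabla$, $D_L^{-1}$ and the traces are bounded from $\|\cdot\|_{k+1}$ to $\|\cdot\|_k$. Also $\|f\|_{C^k}+|f|_{dk}\le C\|f\|_{k+2}$.
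\item[\rm(b)] $\|f_1f_2\|_k\le C(\|f_1\|_{L^\infty}\|f_2\|_k+\|f_1\|_k\|f_2\|_{L^\infty})$. If $\mathsf F$ is smooth, then $\|\mathsf F(x,f)\|_k\le C(1+\|f\|_k)$, where $C$ is polynomial in $\|f\|_{L^\infty}$ and in bounds for finitely many derivatives of $\mathsf F$.
\item[\rm(c)] On invariant functions, the maps $f\mapsto f'$ and $f\mapsto r^{-2}(f-f|_{r=0})$ are bounded from $C^{k+2}$ to $C^k$.
\item[\rm(d)] There are operators $S_t$, $t\ge1$, acting layer by layer, such that for $i\le k$,
\[
\|S_tf\|_k\le Ct^{k-i}\|f\|_i,\qquad\|f-S_tf\|_i\le Ct^{i-k}\|f\|_k .
\]
In particular, $\|f\|_i\le C\|f\|_0^{1-i/k}\|f\|_k^{i/k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{mixed}, interpolate each mode between $L^2$ and $H^k$ and sum by H\"older's inequality. The rest of (a) follows from \eqref{mixed}, \eqref{dioph}, and the trace and Sobolev theorems. For (b), apply the usual Moser inequalities to the Cartesian components, once on each layer and once on each torus $r=\text{const}$. Part (c) is clear away from the axis, and on $M_0$ it follows from
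\[
f'(z)=\int_0^1(\Delta f)(tz)\,t\dd t,\qquad \frac{f(z)-f(0)}{r^2}=\int_0^1f'(tz)\,t\dd t .
\]
For (d), extend each Cartesian component beyond the layer by Seeley's reflection in $r$. Apply a smooth radial Fourier cut-off at frequency $t$ on $\R^2\times\T$, restrict to the layer, and keep the modes with $\Lambda^d\le t$. All these operations commute with the group action. The bounds follow from the isotropic ones and \eqref{mixed}.
\end{proof}

We shall also use the standard inequality
\begin{equation}\label{prod}
\|cf\|_{H^k}\le C\big(\|c\|_{L^\infty}\|f\|_{H^k}+\|c\|_{C^k}\|f\|\big)
\end{equation}
and its analogue with $\|\Lambda^kf\|$ and $|c|_k$. Finally, we fix cut-off functions $\chi_j(r)$, $0\le j\le N+1$, with disjoint supports and with $\chi_j=1$ near $r=r_j$.

\section{Variable Coefficient Linearized Problem}\label{sec.lin}

\subsection{Basic States}\label{sec.basic}
After a smooth parametrization of the domain, the data are a smooth metric $g$ on $\{r\le2\}$ and the profiles. The unknown is an admissible map $Y:M\to M$, and $h=Y^*g$. Fix an admissible $Y_0=(y_0,\varphi_0):M\to M$ such that $h_0=Y_0^*g$ satisfies \eqref{stable}. We do not assume that it satisfies \eqref{EQ}. Set
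\[
\mathsf K_k=2+\kappa^{-1}+\|g\|_{C^k}+\|g^{-1}\|_{L^\infty}+\|DY_0\|_{C^k}+\operatorname{Lip}(Y_0^{-1})+\|p\|_{C^k}.
\]
A constant is \emph{controlled} if it is at most $\mathsf K_i^{\,i}$, where $i$ depends only on the $r_j$, the $\iota_j$ and the orders of the norms in the estimate. In Sections \ref{sec.lin}, \ref{sec.wp} and \ref{sec.NM}, the symbol $\lesssim$ hides a controlled constant.

Let $\cZ$ be the space of continuous, piecewise smooth maps $\zeta:M\to\R^3$ with $\zeta_\perp\cdot y_0=0$ on $\p M$. For small $\zeta\in\cZ$ put
\[
Y_\zeta=\Big(\frac{y_0+\zeta_\perp}{\sqrt{1+|\zeta_\perp|^2}},\ \varphi_0+\zeta_3\Big),\qquad h=Y_\zeta^*g,\qquad \cF(\zeta)=(f,f_\Gamma).
\]
We work with basic states that satisfy
\begin{equation}\label{ball}
\zeta\in\cZ,\qquad\|\zeta\|_\ell\le\rho .
\end{equation}
Here $\ell\ge3$ depends only on $\tau$, and $\rho^{-1}\ge1$ is controlled. We shall increase $\ell$ and decrease $\rho$ finitely many times.

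For small $\rho$, the map $Y_\zeta$ is a small Lipschitz perturbation of the bi-Lipschitz map $Y_0$, so it is injective. It sends $\p M$ into $\p M$. By invariance of domain it sends $\p M$ onto $\p M$, and the interior of $M$ onto the bounded component of the complement of $\p M$. Thus $Y_\zeta$ is admissible, and $\|h^{-1}\|_{L^\infty}\lesssim1$.

A quantity $Q$ depending on $\zeta$ is \emph{tame} if, under \eqref{ball},
\[
\|Q\|_k\lesssim1+\|\zeta\|_{k+\ell}\qquad\text{for all }k\ge0 .
\]
After an increase of $\ell$, each operation in Lemma \ref{lem.calc}(a)--(c) preserves tameness. Hence $G$, $J^{\pm1}$, $\lambda$, $\lambda'$, $V'$, $\eta$, $\fr$, $\bn|_\Gamma$ and $\cF(\zeta)$ are tame.

\subsection{The Effective Linear Problem}\label{sec.eff}

\begin{lemma}\label{lem.id}
Let $A,\tilde A$ be piecewise smooth and orthogonal to $L$. Then, in each layer,
\begin{gather}
\Div b=0,\qquad b\cdot\nabla s=-D_Lu,\qquad\av{b_3}=\av u',\qquad\av b\times L=0,\label{id1}\\
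A-\av A=D_L^{-1}(b\times L),\qquad\nabla u=T_1D_L^{-1}(b\times L)-b\times\Theta.\label{id2}
\end{gather}
For every bounded invariant function $c$,
\begin{equation}\label{hel}
\int_Mc\,\tilde A\cdot b=\int_Mc\,(\tilde ub+u\tilde b)\cdot\nabla\alpha .
\end{equation}
If $\tilde A\in\cV_h$ and $E$ is a piecewise smooth field, then
\begin{equation}\label{green}
\int_M\curl E\cdot\tilde A=\int_ME\cdot\tilde b+\int_\Gamma\tilde\psi\,\big[J^{-1}E\cdot L\big].
\end{equation}
\end{lemma}

\begin{proof}
For $r>0$ we can write $A=u\nabla\alpha+v\nabla s$. Then $b=\nabla u\times\nabla\alpha+\nabla v\times\nabla s$, and so
\[
b\cdot\nabla s=-D_Lu,\qquad b\cdot\nabla\alpha=D_Lv,\qquad b_3=\p_su-\p_\theta v .
\]
Cartan's formula gives $D_LA=b\times L$ and $T_1A=b\times\Theta+\nabla u$. This proves \eqref{id1} and \eqref{id2}. Next, $\tilde A\cdot b=\tilde uD_Lv-\tilde vD_Lu$, and integration by parts on each torus gives \eqref{hel}. Finally, \eqref{green} follows from the divergence theorem and $(E\times\tilde A)\cdot\nabla s=-\tilde u\,E\cdot L$.
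\end{proof}

In particular $\fa_h$ is symmetric. The next lemma is the classical representation of the equilibrium current (see Hamada \cite{Hamada}), with a remainder that is linear in $f$.

\begin{lemma}\label{lem.R}
The field $\cR=\curl H-\lambda L-p'\eta\times\nabla s$ satisfies $\Div\cR=0$, $\cR\times L=f$, and
\[
\cR=\curl f^\sharp+f^\flat\Theta,\qquad\text{where}\quad f^\sharp=D_L^{-1}f,\quad f^\flat=r^{-2}\av f\cdot\nabla s .
\]
Moreover $f^\sharp\cdot L=0$. The quantities $\cR,f^\sharp,f^\flat$ are tame, and their $L^\infty$ norms are $\lesssim\|f\|_\ell$.
\end{lemma}

\begin{proof}
The first two identities follow from $\nabla p\cdot\curl\eta=0$ and $(\eta\times\nabla p)\times L=J\nabla p$. Hence $D_L\cR=\curl(\cR\times L)=\curl f$, and $\cR-\av\cR=\curl f^\sharp$.

The curl of an invariant field has no radial component, so neither has $\av\cR$. The third component of $\av\cR$ vanishes by the definition of $\lambda$, because $(\eta\times\nabla s)_3=-T_1D_L^{-1}J$ has mean zero. Thus $\av\cR$ is a multiple of $\Theta$, and $\av\cR\times L=\av f$ identifies the factor. The remaining claims follow from $f\cdot L=0$ and Lemma \ref{lem.calc}.
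\end{proof}

The \emph{effective linear problem} is to find $A\in\cV_h$ such that
\begin{subequations}\label{eff}
\begin{alignat}{2}
\mathbb L_eA&:=\big\{\curl(Gb+p'u\eta)-\lambda b\big\}\times L+p'(\eta\cdot b+V'u)\nabla s=f&\quad&\text{in each }M_j,\label{eff.a}\\
\mathbb B_eA&:=\big[p'u+J^{-1}H\cdot b\big]-\fr\psi=f_\Gamma&&\text{on }\Gamma.\label{eff.b}
\end{alignat}
\end{subequations}
Multiply \eqref{eff.a} by a field $\tilde w$ with $L\times\tilde w=\tilde A\in\cV_h$, and use \eqref{green} and Lemma \ref{lem.R}. We find that $A\in\cV_h$ solves \eqref{eff} if and only if
\begin{equation}\label{weak}
\fa_h(A,\tilde A)=\int_M\big(f^\sharp\cdot\tilde b+f^\flat\tilde u\big)-\int_\Gamma f_\Gamma\tilde\psi\qquad\text{for all }\tilde A\in\cV_h .
\end{equation}

Let $w$ be a piecewise smooth field and $u=w\cdot\nabla s$. On each side of $\Gamma$ write $w=w^\top+u\bn$. This is the $h$-orthogonal splitting into tangential and normal parts. The area density of $Y_\zeta(\Gamma)$ equals $J|\nabla s|_h$ and is the same on both sides. Therefore $J^{-1}DY_\zeta\bn$, which is the unit normal divided by this density, is continuous. It follows that
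\begin{equation}\label{cont}
[DY_\zeta w]=0\quad\Longleftrightarrow\quad[w^\top]=0\ \text{ and }\ [Ju]=0 .
\end{equation}
The matrix $\p Y_\zeta/\p\zeta$ is continuous and close to the identity. On $\p M$ it maps the plane $\{\xi_\perp\cdot y_0=0\}$ onto the tangent plane of $\p M$. Hence the relation
\begin{equation}\label{xiw}
(\p Y_\zeta/\p\zeta)\,\xi=DY_\zeta\,w
\end{equation}
is a bijection between $\xi\in\cZ$ and the piecewise smooth fields $w$ with $L\times w\in\cV_h$ and $[w^\top]=0$.

\begin{lemma}\label{lem.lin}
Let $\xi\in\cZ$, let $w$ be given by \eqref{xiw}, and let $A=L\times w$. Then
\[
\cF'(\zeta)\xi=-(\mathbb L_eA,\mathbb B_eA)+\big(\mathscr L_wf-\cR\times b,\ w^\top\cdot\nabla f_\Gamma\big),
\]
where $\mathscr L_wf=w\cdot\nabla f+(Dw)^{\mathsf T}f+(\Div w)f$.
\end{lemma}

\begin{proof}
The variation of $h$ is its Lie derivative along $w$. Regard $L$ as a vector density. Then $f$ is a covector density and $\Pi$ is a scalar, and both are built covariantly from $(h,L,p)$. The Lie derivatives of $L$ and $p$ are $\curl(L\times w)=b$ and $\pi:=p'u$. The variations of $f$ and $\Pi$ due to $h$ alone are therefore
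\[
\dot f=\mathscr L_wf-\big\{\curl(Gb)\times L+\curl H\times b-J\nabla\pi\big\},\qquad
\dot\Pi=w\cdot\nabla\Pi-\pi-J^{-1}H\cdot b .
\]
By the definition of $\cR$ and \eqref{id1},
\[
\curl H\times b=\cR\times b-\lambda b\times L+p'(\eta\cdot b)\nabla s+(D_L\pi)\eta .
\]
Furthermore,
\[
(D_L\pi)\eta-J\nabla\pi=(\nabla\pi\times\eta)\times L=\curl(\pi\eta)\times L+\pi V'\nabla s .
\]
This gives the first component. The second follows from $[w\cdot\nabla\Pi]=w^\top\cdot\nabla f_\Gamma+\fr\psi$.
\end{proof}

\subsection{Ellipticity of the Front}
The next two lemmas rest on the non-parallel condition \eqref{nonpara}.

\begin{lemma}\label{lem.front}
Every $A\in\cV_h$ satisfies $\|\psi\|_{H^{1/2}(\Gamma)}\le C\|b\|$. The constant depends only on the $r_j$, the $\iota_j$ and, polynomially, on the $C^{\tau+1}$ norms of the traces of $J$ and $J^{-1}$.
\end{lemma}

\begin{proof}
Since $b$ is divergence free in each layer, its normal traces are bounded in $H^{-1/2}$ by $C\|b\|$. By \eqref{id1},
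\begin{equation}\label{onesided}
\|L^\pm\cdot\nabla u^\pm\|_{H^{-1/2}(\Gamma_j)}\le C\|b\| .
\end{equation}
By \eqref{nonpara}, the symbol of the pair $(L^+\cdot\nabla,L^-\cdot\nabla)$ is elliptic:
\[
|n+m\iota_j|+|n+m\iota_{j-1}|\ge C^{-1}(|m|+|n|).
\]
Since $\psi=J^\pm u^\pm$, we obtain
\[
\|\psi\|_{H^{1/2}(\Gamma_j)}\le C\big(\|b\|+\|\psi\|_{H^{-1/2}(\Gamma_j)}\big).
\]
By interpolation, the last norm may be replaced by that of $H^{-\tau-1/2}(\Gamma_j)$. By \eqref{dioph} and \eqref{onesided}, this weaker norm is at most $C(\|b\|+|\av{u^-}(r_j)|)$. Finally, $\av u'=\av{b_3}$ and $u=0$ on the axis, so
\[
|\av{u^-}(r_j)|\le C\big(\|b\|+\|\psi\|_{L^2(\Gamma_{j-1})}\big),
\]
where the last term is absent for $j=1$. Induction on $j$ completes the proof.
\end{proof}

\begin{lemma}\label{lem.slip}
For every $A\in\cV_h$ there is $\xi\in\cZ$ whose field $w$ satisfies $L\times w=A$. One has $\|\xi\|_{L^\infty}\lesssim\|A\|_{L^\infty}$, and $\xi$ is tame if $A$ is tame.
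\end{lemma}

\begin{proof}
The field $w_*=|L|^{-2}A\times L$ satisfies $L\times w_*=A$. By \eqref{nonpara}, $L^+$ and $L^-$ form a basis of the tangent plane of $\Gamma_j$. Hence $[w_*^\top]=c_j^+L^+-c_j^-L^-$ for unique functions $c_j^\pm(\theta,x_3)$. On the side $\pm$ of each $\Gamma_j$, subtract $\chi_jc_j^\pm L$ from $w_*$. The resulting field $w$ satisfies $L\times w=A$ and $[w^\top]=0$. Define $\xi$ by \eqref{xiw}. The bounds follow from Lemma \ref{lem.calc}.
\end{proof}

\section{Well-posedness of the Linearized Problem}\label{sec.wp}

\begin{theorem}\label{thm.lin}
One can choose $\ell$ and $\rho$ so that the following holds under \eqref{ball}. The metric $h$ is strictly stable. Problem \eqref{eff} has a solution $A\in\cV_h$ such that $A$ and $W=(b,u)$ are tame, and
\begin{equation}\label{low}
\|W\|_0\lesssim\|\cF(\zeta)\|_\ell,\qquad\|A\|_{L^\infty}\lesssim\|W\|_\ell .
\end{equation}
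\end{theorem}

\subsection{Well-Posedness in $L^2$}\label{sec.L2}
We lift a function $\psi$ on $\Gamma$ to a function $\Psi$ on $M$ as follows. Multiply its mode $(m,n)$ on $\Gamma_j$ by $\chi_j(r)e^{-(1+|m|+|n|)|r-r_j|}$, and sum over $j,m,n$. This lifting commutes with the group action, and $\|\Psi\|_{H^1}\le C\|\psi\|_{H^{1/2}}$. Every $A\in\cV_h$ has a unique decomposition
\begin{equation}\label{split}
A=A^0+J^{-1}\Psi\nabla\alpha,
\end{equation}
where $A^0\cdot L=0$ and $u^0=A^0\cdot\Theta$ vanishes on the boundary of every layer. Conversely, any such $A^0$ and any smooth $\psi$ define an element of $\cV_h$. Set
\[
U=(b^0,u^0,\Psi,\nabla\Psi,\psi)\in L^2(M)^8\times L^2(\Gamma),\qquad b^0=\curl A^0,
\]
and let $\mathscr H$ be the closure of the set of these vectors. The Hilbert space $\mathscr H$ is independent of $h$ and invariant under $\T^2$. By \eqref{split}, $W=(b,u)=\mathsf MU$ with a tame matrix $\mathsf M$. Lemma \ref{lem.front} gives the equivalence
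\begin{equation}\label{equiv}
\|W\|\lesssim\|U\|\lesssim\|W\| .
\end{equation}

We next express $\fa_h$ in terms of $U$. Only the term with $\lambda$ needs attention. Let
\[
\mathfrak h(A,\tilde A)=\int_M\chi_0^2\,\tilde A\cdot b=\mathfrak h(A^0,\tilde A^0).
\]
The operator $\curl$ has closed range in $L^2(M_0)$; see \cite{Schwarz}. So $b=\curl A_*$ in $M_0$ for some $A_*$ with $\|A_*\|\le C\|b\|$. Since $\curl(\chi_0^2\tilde A)=\chi_0^2\tilde b+(\chi_0^2)'\tilde uL$, integration by parts gives
\begin{equation}\label{hbound}
|\mathfrak h(A,\tilde A)|\le C\|b\|\big(\|\tilde b\|+\|\tilde u\|\big).
\end{equation}
Thus $\mathfrak h$ defines a bounded form on $\mathscr H$, invariant under $\T^2$.

Write $\lambda=\lambda(0)\chi_0^2+c$ and apply \eqref{hel} to $c$. The field $c\nabla\alpha$ is tame by Lemma \ref{lem.calc}(c). Therefore
\[
\fa_h(A,\tilde A)=(\mathsf CU,\tilde U)-\lambda(0)\,\mathfrak h(U,\tilde U),
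\]
where $\mathsf C$ is multiplication by a tame matrix on $M$ and by $\fr$ on $\Gamma$.

The coefficients $\mathsf C$ and $\lambda(0)$ arise from $h$ by finitely many of the operations in Lemma \ref{lem.calc}(a)--(c). Hence there is $k_2$, depending only on $\tau$, such that for $h$ near $h_0$ in $C^{k_2}$,
\begin{equation}\label{pert}
|(\fa_h-\fa_{h_0})(U,U)|\lesssim\|h-h_0\|_{C^{k_2}}\|U\|^2 .
\end{equation}
By \eqref{stable} and \eqref{equiv}, $\|U\|^2\lesssim\fa_{h_0}(U,U)$. Also $\|h-h_0\|_{C^{k_2}}\lesssim\|\zeta\|_\ell$. For small $\rho$ we conclude that
\begin{equation}\label{coer}
\|U\|^2\lesssim\fa_h(U,U)\qquad\text{on }\mathscr H .
\end{equation}
In particular, $h$ is strictly stable.

By Lemma \ref{lem.R}, the right side of \eqref{weak} equals $(Z,\tilde U)$, where $Z$ is tame and $\|Z\|\lesssim\|\cF(\zeta)\|_\ell$. The Lax--Milgram theorem gives a solution $U\in\mathscr H$ with $\|U\|\lesssim\|Z\|$. This proves the first bound in \eqref{low} for $W=\mathsf MU$.

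Several relations pass to the closure. The identities \eqref{id1} and the second identity in \eqref{id2} hold in the sense of distributions in each layer, and $\av u=\int_0^s\av{b_3}\dd s$ on $M_0$. By \eqref{id2}, convergence in $\mathscr H$ implies convergence of each mode of $u^0$ in $H^1$. So these modes have zero traces. Finally, testing with $\tilde A=L\times\tilde w$, where $\tilde w$ is supported in the interior of a layer, shows that \eqref{eff.a} holds in the sense of distributions. This includes the axis.

\subsection{Tangential Derivatives}

\begin{lemma}\label{lem.tan}
For all $k\ge0$, $\|\Lambda^{dk}U\|+\|\Lambda^{dk}W\|\lesssim1+\|\zeta\|_{k+\ell}$.
\end{lemma}

\begin{proof}
Both $\mathscr H$ and $\mathfrak h$ are invariant. Difference quotients along the group action and \eqref{coer} show, by induction on $|a|$, that $T^aU\in\mathscr H$ and
\[
\fa_h(T^aU,\tilde U)=\big(T^aZ-T^a(\mathsf CU)+\mathsf CT^aU,\ \tilde U\big).
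\]
By Leibniz' rule and the angular version of \eqref{prod},
\[
\|\Lambda^iU\|\lesssim\|\Lambda^iZ\|+|\mathsf C|_1\|\Lambda^{i-1}U\|+|\mathsf C|_i\|U\| .
\]
We have $|\mathsf C|_1+\|U\|\lesssim1$, so the middle term is absorbed by interpolation. Take $i=dk$ and use $|\mathsf C|_{dk}\lesssim\|\mathsf C\|_{k+2}$. This gives the bound for $U$. The bound for $W=\mathsf MU$ follows from the same product inequality.
\end{proof}

\subsection{Normal Derivatives and the Magnetic Axis}
In the next lemma no bound on $\nu$ is assumed. The condition $\av b\times L=0$, which says that the transform is not perturbed, takes its place.

\begin{lemma}\label{lem.divcurl}
Let $k\ge0$ and $\Lambda b,S\in H^k(M_j)$. Suppose that
\[
\Div b=0,\qquad\av b\times L=0,\qquad\curl(Gb)=S+\nu L,
\]
where $\nu$ is an invariant distribution. Then $b\in H^{k+1}(M_j)$ and
\[
\|b\|_{H^{k+1}}\lesssim\mathsf N:=\|(S,\Lambda b)\|_{H^k}+\|G\|_{C^{k+1}}\|(S,\Lambda b)\| .
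\]
\end{lemma}

\begin{proof}
\emph{Step 1: away from the axis.} Use cylindrical components. Write $b_t=(b_\theta,b_3)$, let $G_t$ be the corresponding $2\times2$ block of $G$, and set $L^\perp=L\times e_r$. The divergence equation and the tangential part of the curl equation give
\[
\p_rb_r=E_1,\qquad\p_rb_t=E_2+\nu\,G_t^{-1}L^\perp .
\]
Here $E_1,E_2$ are linear in $S,b,Tb$, with coefficients depending smoothly on $G$ and $\nabla G$. Differentiating $L^\perp\cdot\av{b_t}=0$ in $r$, we find
\[
\nu\,\av{L^\perp\cdot G_t^{-1}L^\perp}=-L^\perp\cdot\av{E_2}-\p_rL^\perp\cdot\av{b_t}.
\]
The coefficient of $\nu$ is positive, with a controlled inverse. By \eqref{prod}, first $\nu$ and then $\p_rb$ have $H^k$ norm $\lesssim\mathsf N$ outside any fixed neighborhood of the axis.

\emph{Step 2: near the axis.} Replace $(b,\nu)$ by $(\chi_0b,\chi_0\nu)$ and modify $S$ accordingly. The fields are now supported in the interior of $M_0$. We have $\av b=cL$ with $c=\av{b_3}$, and
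\[
\|(b,\Div b,S,c)\|_{H^k}+\|\nu\|_{H^{k-1}}\lesssim\mathsf N .
\]
The bound for $\nu$ comes from the third component of the curl equation.

Let $\jmath_\delta$ be a radial mollifier, $Q=\nabla^k(\jmath_\delta*\cdot)$ and $v=Qb$. The $k$ tensor indices are summed in all products below, and all bounds are uniform in $\delta$. The identity
\[
\int\nabla(Gv):\nabla v=\int\curl(Gv)\cdot\curl v+\int\Div(Gv)\Div v
\]
and the positivity of $G$ yield
\[
\|\nabla v\|^2\lesssim\Big|\int\curl(Gv)\cdot\curl v\Big|+\mathsf N^2 .
\]
By Friedrichs' commutator lemma and \eqref{prod}, $\|\curl(Gv)-Q(\nu L)\|\lesssim\mathsf N$. In particular $\|Q(\nu L)\|\lesssim\|\nabla v\|+\mathsf N$, and
\[
\|\nabla v\|^2\lesssim\Big|\int Q(\nu L)\cdot Q\curl b\Big|+\mathsf N^2 .
\]
The operator $Q^*Q$ commutes with the group action, and $\nu L$ is invariant. We may therefore replace $\curl b$ in the last integral by its average $\nabla c\times L+2\iota_0c\,e_3$. Since $L$ is affine, Friedrichs' lemma gives
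\[
\|Q(\nu L)-(Q\nu)L\|\lesssim\|\nu\|_{H^{k-1}},\qquad\|Q\curl\av b-(Q\nabla c)\times L\|\lesssim\|c\|_{H^k}.
\]
The leading terms $(Q\nu)L$ and $(Q\nabla c)\times L$ are orthogonal at every point. Since $\|Q\nabla c\|\le\|\nabla v\|$, we get $\|\nabla v\|^2\lesssim\mathsf N\|\nabla v\|+\mathsf N^2$. Let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.lin}}
Set $q=p'(\eta\cdot b+V'u)$ and
\[
\Xi=\curl(Gb+p'u\eta)-\lambda b-\lambda'uL-\cR .
\]
By \eqref{id1}, $\Div\Xi=0$. By \eqref{eff.a} and Lemma \ref{lem.R}, $\Xi\times L=-q\nabla s$. Taking the curl gives
\[
D_L\Xi=\nabla s\times\nabla q=(T_1q)e_3-(T_2q)\Theta,
\]
and taking the average gives $(\av\Xi+\av q\Theta)\times L=0$. Hence $\curl(Gb)=S+\nu L$, where $\nu$ is an invariant distribution and
\[
S=\cR+\lambda b+\lambda'uL-\curl(p'u\eta)+(T_1D_L^{-1}q)e_3-(T_2D_L^{-1}q+\av q)\Theta .
\]
We substitute for $\nabla u$ from \eqref{id2}. Then $S-\cR$ is a finite sum of terms $c_1\mathsf T(c_2W)$, where $c_1,c_2$ are tame and $\mathsf T$ is an angular Fourier multiplier of order at most $d$. No normal derivative of $W$ occurs.

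We first prove smoothness. Suppose that $\Lambda^iW\in H^k$ for all $i$, which holds for $k=0$ by Lemma \ref{lem.tan}. Then $\Lambda^iS\in H^k$, and $\Lambda^iu\in H^{k+1}$ by \eqref{id2}. Apply Lemma \ref{lem.divcurl} to $T^ab$, by induction on $|a|$. The additional source $\curl(GT^ab-T^a(Gb))$ involves only lower values of $|a|$ and so lies in $H^k$. Thus $\Lambda^iW\in H^{k+1}$ for all $i$. It follows that $W$ is piecewise smooth.

We next prove tameness. After increasing $\ell$, Lemma \ref{lem.tan} gives $\|\Lambda^dW\|+\|S\|\lesssim1$. By \eqref{prod} and \eqref{id2},
\[
\|S\|_{H^k}+\|u\|_{H^{k+1}}\lesssim\|\Lambda^dW\|_{H^k}+1+\|\zeta\|_{k+\ell}.
\]
Lemma \ref{lem.divcurl} and \eqref{mixed} now give
\[
\|W\|_{H^{k+1}}\lesssim\|W\|_{H^{k+1}}^{k/(k+1)}\|\Lambda^{d(k+1)}W\|^{1/(k+1)}+1+\|\zeta\|_{k+\ell}.
\]
By Young's inequality and Lemma \ref{lem.tan}, $W$ is tame.

Finally, define
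\[
A=D_L^{-1}(b\times L)+\av u\nabla\alpha .
\]
Since $\av u$ vanishes on the axis, Lemma \ref{lem.calc} shows that $A$ is piecewise smooth, is tame, and satisfies \eqref{low}. When $(b,u)$ comes from an element of $\cV_h$, this formula recovers that element up to an invariant multiple of $\nabla s$, which affects neither $b$ nor $u$. By closure, $A\cdot L=0$, $\curl A=b$ and $A\cdot\Theta=u$. The traces of $u^0$ vanish, so $A\in\cV_h$, with front $\psi$. It satisfies \eqref{weak}, and hence \eqref{eff}.\qed

\section{Approximate Solutions}\label{sec.app}

In this section we assume the hypotheses of Theorem \ref{thm2}. Parametrize $\Omega_\eps$ by
\[
(y,\varphi)\mapsto(R\cos\varphi,R\sin\varphi,-\eps y_2),\qquad R=1+\eps y_1,
\]
so that $g=\eps^2|\mathrm dy|^2+R^2\mathrm d\varphi^2$.

\begin{proposition}\label{prop.app}
Let $n_0\ge4$ be an integer. There are $\beta_0,c>0$ with the following property. For $0<\beta\le\beta_0$, $p=\beta\eps^{-2}p_*$ and all sufficiently small $\eps$, there is an admissible $Y_0:M\to M$ such that $Y_0-\mathrm{id}=O(\eps)$ and $(f,f_\Gamma)=O(\eps^{n_0-3})$ in every $C^k$, and such that $h_0=Y_0^*g$ satisfies \eqref{stable} with $\kappa=c\beta\eps^2$.
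\end{proposition}

It is convenient to divide $J,V,\eta,\psi$ by $\eps^2$, to multiply $p,\Pi$ by $\eps^2$, and to multiply $\fr$ by $\eps^4$. We keep $G$ and $H$. This leaves $f$ and $\fa_h$ unchanged, and we use the rescaled quantities for the rest of the section. Thus $p=\beta p_*$, and for the metric $g$ itself
\[
J_g=R,\qquad G_g=\operatorname{diag}(R^{-1},R^{-1},\eps^{-2}R).
\]
Below, constants are independent of $\eps$ and of $\beta\in(0,1]$. The symbol $O(\cdot)$ for functions refers to every piecewise $C^k$ norm.

\subsection{Construction}
We adapt the large aspect ratio expansion of Shafranov \cite{Shafranov} to step profiles.

\emph{Step 1: the axisymmetric equations.} Let $y(z)$ be a continuous, piecewise smooth map of the unit disc. Suppose that it is close to the identity and equal to it on $r=1$. Put
\[
D=\det(\p y/\p z),\qquad\mathsf s=s\circ y^{-1},\qquad I(s)=\av{D/R}^{-1}.
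\]
In the coordinates $(y,\varphi)$, consider the vector density
\[
\mathbf B=R^{-1}I(\mathsf s)e_3+\iota\,e_3\times\nabla\mathsf s,\qquad\text{for which}\qquad G_g\mathbf B=\eps^{-2}Ie_3+\iota R^{-1}e_3\times\nabla\mathsf s .
\]
A direct computation gives the force and the total pressure:
\begin{equation}\label{GS}
\begin{aligned}
\curl(G_g\mathbf B)\times\mathbf B-R\nabla p&=-R^{-1}\big\{\iota^2\Delta^*\mathsf s+\eps^{-2}II'+R^2p'\big\}\nabla\mathsf s,\\
\Pi&=p+\tfrac12R^{-2}\big(\iota^2|\nabla\mathsf s|^2+\eps^{-2}I^2\big),
\end{aligned}
\end{equation}
where $\Delta^*=\Delta-\eps R^{-1}\p_{y_1}$. We seek $I^2$ in the form $c_*+2\eps^2\mu(s)$, with $c_*$ constant, $\mu$ piecewise smooth and $\mu(0)=0$. The equations for $(y,\mu,c_*)$ are
\begin{equation}\label{sys}
\begin{gathered}
\iota^2(\Delta^*\mathsf s)\circ y+\mu'+R^2p'=0,\qquad
\big[\iota^2|\nabla\mathsf s|^2\circ y+2\mu+2R^2p\big]=0,\\
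(c_*+2\eps^2\mu)^{1/2}\av{D/R}=1 .
\end{gathered}
\end{equation}
They are regular at $\eps=0$. There they have the solution $y=z$, $c_*=1$, $\mu=\mu_0$, where $\mu_0'=-2\iota^2-p'$ and $[\mu_0]=-[\iota^2s+p]$.

\emph{Step 2: expansion in $\eps$.} Let $(\dot y,\dot\mu,\dot c)$ be the coefficient of $\eps^k$ in a formal solution, $k\ge1$, and let $v=z\cdot\dot y$. The equations at this order are
\begin{equation}\label{order}
-\iota^2\Delta v+\dot\mu'=a_1,\qquad\big[\iota^2(v-r\p_rv)+\dot\mu\big]=a_2,\qquad\av v'+\tfrac12\dot c=a_3,
\end{equation}
with $[v]=0$, with $v=0$ at $r=0$ and $r=1$, and with $\dot\mu(0)=0$. The sources are determined by the lower orders. By induction they are piecewise smooth and contain finitely many modes in $\theta$, and $a_3$ is invariant.

The third equation and the end conditions determine $\dot c$ and $\av v$. The averages of the first two equations then determine $\dot\mu$.

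For a mode $m\ne0$, take a smooth solution of the Poisson equation in the inner disc. Continue it outward by the ordinary differential equation and the jump conditions. To obtain $v=0$ at $r=1$, add a multiple of the homogeneous solution that equals $r^{|m|}e^{im\theta}$ in the inner disc. This is possible because that solution does not vanish at $r=1$. Indeed, write it as $rv_*(r)e^{im\theta}$. Then $v_*$ and $\iota^2r^3\p_rv_*$ are continuous, and
\[
\p_r(\iota^2r^3\p_rv_*)=(m^2-1)\iota^2rv_* .
\]
So $v_*$ is positive and nondecreasing for $r>0$.

Having found $v$, we may take any continuous, piecewise smooth $\dot y$ with finitely many modes such that $z\cdot\dot y=v$ and $\dot y=0$ on $r=1$. One choice is
\[
\dot y=\chi_0\int_0^1\nabla v(tz)\dd t+(1-\chi_0)r^{-2}vz .
\]
At first order, $a_1=(\iota^2-2p')x_1$, $a_2=-2[p]x_1$ and $a_3=0$. There we take $\dot\mu=0$, $\dot c=0$ and $\dot y=-\sigma(r)e_1$, where $\sigma$ is continuous, smooth at the origin, and
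\begin{equation}\label{shift}
\p_r^2\sigma+3r^{-1}\p_r\sigma=1-2\iota^{-2}p',\qquad[\iota^2r\p_r\sigma+2p]=0,\qquad\sigma(1)=0 .
\end{equation}
We truncate the series after the order $\eps^{n_0}$. Then \eqref{sys} holds up to $O(\eps^{n_0+1})$, and $I^2=c_*+2\eps^2\mu+O(\eps^{n_0+1})$. The force in \eqref{GS} and the jump of $\Pi$ are therefore $O(\eps^{n_0-1})$.

\emph{Step 3: straightening the field.} Define $\vartheta(z)=O(\eps)$ by $\av\vartheta=0$ and $1+\p_\theta\vartheta=ID/R$. In the coordinates $(z,\varphi)$, the flux form of $\mathbf B$ is $\mathrm ds\wedge(\mathrm d\theta+\mathrm d\vartheta-\iota\,\mathrm d\varphi)$. The function $\vartheta$ may jump across the sheets. Using \eqref{nonpara}, set
\[
\vartheta_2=\sum_{j=1}^N\chi_j(r)\frac{[\vartheta]}{[\iota]}\Big|_{\Gamma_j},\qquad\vartheta_1=\vartheta-\iota\vartheta_2 .
\]
Both functions are continuous and $O(\eps)$. Identifying $\R^2$ with $\mathbb C$, the map $\Sigma(z,\varphi)=(e^{i\vartheta_1}z,\varphi-\vartheta_2)$ is admissible and preserves $s$. It pulls back $\mathrm ds\wedge(\mathrm d\theta-\iota\,\mathrm dx_3)$, the flux form of $L$, to that of $\mathbf B$. Hence
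\[
Y_0=(y\times\mathrm{id})\circ\Sigma^{-1}
\]
sends the density $L$ to $\mathbf B$. It is $O(\eps)$-close to the identity and commutes with translations in $x_3$. By covariance, $f$ and $f_\Gamma$ are $O(\eps^{n_0-1})$. Undoing the rescaling of $\Pi$ gives the error bound in Proposition \ref{prop.app}.

\subsection{Stability}

\begin{lemma}\label{lem.coef}
For $h_0=Y_0^*g$ one has
\[
J=1+O(\eps),\qquad\eta=e_3+O(\eps),\qquad\lambda=2\iota+O(\eps^2),\qquad\fr=-[\iota^2]+O(\eps),
\]
and
\begin{equation}\label{well}
V'=-\eps^2\big\{2(1-\iota^2)-(1+2\iota^{-2})p'\big\}+O(\eps^3).
\end{equation}
Moreover, if $\cE^2=\int_MGb\cdot b$, then $\|b_\perp\|\le(1+C\eps)\cE$ and $\|b_3\|\le C\eps\cE$.
\end{lemma}

\begin{proof}
The claims for $J$ and $\eta$ follow from $Y_0=\mathrm{id}+O(\eps)$. Since $\p_3Y_0=e_3$,
\[
Gb\cdot b=(1+O(\eps))\big\{|b_\perp|^2+\eps^{-2}(b_3+O(\eps)\cdot b_\perp)^2\big\},
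\]
which gives the last assertion.

Next, $\lambda=\av{H\cdot\Theta}'$, and $2\pi\av{H\cdot\Theta}$ is the circulation of $G_g\mathbf B$ around a level curve of $\mathsf s$. Thus $\av{H\cdot\Theta}=\iota\av{|\p_\theta y|^2/(RD)}$. We have
\[
y=z-\eps\sigma e_1+O(\eps^2),\qquad D=1-\eps\cos\theta\,\p_r\sigma+O(\eps^2).
\]
The terms of order $\eps$ have mean zero, so $\av{H\cdot\Theta}=2\iota s+O(\eps^2)$.

By \eqref{GS}, $\Pi=\frac12c_*\eps^{-2}R^{-2}+p+\iota^2s+\mu_0+O(\eps)$. The first term is a smooth function of $y$ across the sheets. It does not contribute to $\fr$, because $J^{-1}DY_0\bn$ is continuous. Since $(p+\iota^2s+\mu_0)'=-\iota^2$, we get the formula for $\fr$.

Finally, the derivative of the enclosed volume does not depend on the choice of angles, so $V=\av{RD}$. Using $R-R^{-1}=2\eps y_1-\eps^2y_1^2+O(\eps^3)$, we find
\[
V=I^{-1}+\av{D(R-R^{-1})}=c_*^{-1/2}-\eps^2(\mu_0+2\sigma+r\p_r\sigma+s)+O(\eps^3).
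\]
By \eqref{shift}, $(2\sigma+r\p_r\sigma)'=1-2\iota^{-2}p'$. This proves \eqref{well}.
\end{proof}

For $|\iota|<1$ and $p'<0$, formula \eqref{well} gives $p'V'>0$. This is the magnetic well behind Mercier's condition for a circular tokamak \cite{Mercier}. The terms of order one in $\fa_{h_0}$ are those of a straight cylinder. We treat them by a version of Newcomb's computation \cite{Newcomb} for step profiles.

\begin{lemma}\label{lem.cyl}
There is $c_1\in(0,1)$ with the following property. Let $A$ be piecewise smooth, with $A\cdot L=0$, $[u]=0$, and $u=0$ on $\p M$. Then
\[
\cT(A):=-\int_M2\iota A\cdot b-\int_\Gamma[\iota^2]u^2\ \ge\ -(1-c_1)\|b_\perp\|^2-C\|b\|\,\|b_3\| .
\]
\end{lemma}

\begin{proof}
The form $\cT$ is invariant. It suffices to treat one mode $(m,n)$, with uniform constants. We omit the factor $4\pi^2$, and put $\omega=n+m\iota$ and $b_\alpha=r\,b\cdot\nabla\alpha=b_\theta-\iota rb_3$. The function $u$ is continuous and vanishes at $r=0,1$. So \eqref{hel} gives
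\[
\cT=\operatorname{Re}\int_0^1\bar u\,\big(-4\iota b_\alpha+2\iota^2\p_ru\big)\dd r .
\]
By Lemma \ref{lem.id}, $\p_ru=rb_3$ if $m=0$, and in all cases
\begin{equation}\label{moderel}
rb_r=-i\omega u,\qquad\omega(\p_ru-rb_3)=mb_\alpha .
\end{equation}

\emph{Case 1: $m=0$.} Then $|u|\le r\|b_3\|$, and $|\cT|\le C\|b\|\,\|b_3\|$.

\emph{Case 2: $m\ne0$ and $|n|\ge C_0|m|$, where $C_0\ge2$.} Then $|\omega|\ge(C_0-1)|m|$ in every layer. By \eqref{moderel}, $|\cT|\le C\|b\|^2/(C_0-1)$. We fix $C_0$ so that $|\cT|\le\frac12\|b\|^2$.

\emph{Case 3: $m\ne0$ and $|n|<C_0|m|$.} Then $\omega/m$ is bounded. By \eqref{moderel}, up to errors bounded by $C\|b\|\,\|b_3\|$, the quantities $\|b_\perp\|^2$ and $\cT$ are equal to
\[
\mathcal N=\int_0^1\frac{\omega^2}{m^2}\Big(|\p_ru|^2+\frac{m^2}{r^2}|u|^2\Big)r\dd r
\quad\text{and}\quad
\cT_0=\int_0^1\Big(\iota^2-\frac{2\iota\omega}m\Big)\p_r|u|^2\dd r,
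\]
respectively. We have $\iota^2-2\iota\omega/m=(n^2-\omega^2)/m^2$, and the constant $n^2/m^2$ contributes nothing to the integral. Hence
\[
\cT_0=-\int_0^1\frac{\omega^2}{m^2}\,\p_r|u|^2\dd r\ge-\frac{\mathcal N}{|m|}.
\]
This settles $|m|\ge2$. For $|m|=1$ only finitely many $n$ occur, so $|\omega|$ is bounded above and away from zero. With $u_*=u/r$,
\[
\mathcal N+\cT_0=\int_0^1\omega^2|\p_ru_*|^2r^3\dd r .
\]
Since $u_*(1)=0$, Hardy's inequality gives $\int_0^1|u_*|^2r\dd r\le\int_0^1|\p_ru_*|^2r^3\dd r$. Thus $\mathcal N+\cT_0\ge c_1\mathcal N$ for some $c_1\in(0,\frac12]$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop.app}]
Let $A\in\cV_{h_0}$. Since $J=1+O(\eps)$, Lemma \ref{lem.front} gives $\|\psi\|_{H^{1/2}}\le C\cE$, uniformly in $\eps$. In the notation of \eqref{split}, put $\hat A=A^0+\Psi\nabla\alpha$. This field satisfies the hypotheses of Lemma \ref{lem.cyl}, with $\hat u=\psi$ on $\Gamma$, and
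\[
\|\hat A-A\|+\|\hat b-b\|\le C\eps\cE .
\]
By the symmetry in \eqref{hel},
\[
\Big|\int_M\iota(\hat A\cdot\hat b-A\cdot b)\Big|=\Big|\int_M\iota(\hat A-A)\cdot(\hat b+b)\Big|\le C\eps\cE^2 .
\]
Lemmas \ref{lem.coef} and \ref{lem.cyl} therefore give
\[
\cE^2-\int_M2\iota A\cdot b+\int_\Gamma\fr\psi^2\ge(c_1-C\eps)\cE^2 .
\]
We split $\lambda-2\iota$ as we split $\lambda$ in Section \ref{sec.L2}. By \eqref{hel} and \eqref{hbound},
\[
\Big|\int_M(\lambda-2\iota)A\cdot b\Big|\le C\eps^2\cE(\cE+\|u\|).
\]
Also $\|\eta\cdot b\|\le C\eps\cE$ and $|p'|\le C\beta$. For small $\eps$, \eqref{well} gives $p'V'\ge c_2\beta\eps^2$ with $c_2>0$. Altogether, for $\eps\le\beta$,
\[
\fa_{h_0}(A,A)\ge(c_1-C\eps)\cE^2-C\beta\eps\,\cE\|u\|+c_2\beta\eps^2\|u\|^2 .
\]
The middle term is at most $\frac14c_1\cE^2+C\beta^2\eps^2\|u\|^2$ in absolute value. Choosing first $\beta_0$ and then $\eps$ small, we obtain
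\[
\fa_{h_0}(A,A)\ge\tfrac12c_1\cE^2+\tfrac12c_2\beta\eps^2\|u\|^2 .
\]
Since $\|b\|\le C\cE$, this is \eqref{stable} with $\kappa=c\beta\eps^2$.
\end{proof}

\section{Nash--Moser Iteration}\label{sec.NM}

We return to the setting of Section \ref{sec.basic}. The stability constant in Proposition \ref{prop.app} tends to zero with $\eps$, so we need a smallness condition that is polynomial in the data. The scheme is a standard one with an approximate inverse, as in \cite{Moser,Zehnder}.

\begin{theorem}\label{thm.NM}
There is an integer $k_1$, depending only on the $r_j$ and the $\iota_j$, with the following property. If $h_0$ satisfies \eqref{stable} and $\|\cF(0)\|_0\le\mathsf K_{k_1}^{-k_1}$, then there is $\zeta$ satisfying \eqref{ball} such that
\[
\cF(\zeta)=0,\qquad\|\zeta\|_\ell\lesssim\|\cF(0)\|_0^{4/5}.
\]
The map $Y_\zeta$ is admissible and strictly stable.
\end{theorem}

\subsection{Iterative Scheme}
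For $\zeta$ as in \eqref{ball}, let $A$ and $W$ be given by Theorem \ref{thm.lin}, and let $\xi\in\cZ$ be given by Lemma \ref{lem.slip}. Write $F=\cF(\zeta)$. After a last increase of $\ell$,
\begin{equation}\label{tame}
\|F\|_k+\|W\|_k+\|\xi\|_k\lesssim1+\|\zeta\|_{k+\ell},\qquad\|W\|_0\lesssim\|F\|_\ell,\qquad\|\xi\|_0\lesssim\|W\|_\ell .
\end{equation}
By Lemmas \ref{lem.R} and \ref{lem.lin}, $\|F+\cF'(\zeta)\xi\|_0\lesssim\|F\|_\ell\|\xi\|_\ell$. The map $\cF$ is a smooth nonlinear differential operator of second order. If $\zeta+\hat\xi$ also satisfies \eqref{ball}, Taylor's formula gives
\begin{equation}\label{quad}
\|\cF(\zeta+\hat\xi)\|_0\lesssim\|F\|_\ell\|\xi\|_\ell+\|\hat\xi\|_\ell^2+\|\hat\xi-\xi\|_\ell .
\end{equation}

The operators $S_t$ need not preserve $\cZ$, so we correct them. Given a piecewise smooth $\xi$, subtract $\chi_j[\xi]$ on the outer side of each $\Gamma_j$. Subtract also $\chi_{N+1}$ times the trace of $(\xi_\perp\cdot y_0)(y_0,0)$ on $\p M$. This defines a projection $\mathcal P$ onto $\cZ$, with $\|\mathcal P\xi\|_k\lesssim\|\xi\|_{k+1}$. For $\xi\in\cZ$, the operators $\mathcal S_t=\mathcal PS_t$ satisfy
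\begin{equation}\label{smooth}
\|\mathcal S_t\xi\|_k\lesssim t^{k+1-i}\|\xi\|_i\quad(i\le k+1),\qquad\|\xi-\mathcal S_t\xi\|_k\lesssim t^{k+1-i}\|\xi\|_i\quad(i\ge k+1).
\end{equation}
We may assume that $\cF(0)\ne0$. Define
\[
t_0=\|\cF(0)\|_0^{-1},\qquad t_{n+1}=t_n^{3/2},\qquad\zeta_0=0,\qquad\zeta_{n+1}=\zeta_n+\mathcal S_{t_n}\xi_n,
\]
where $F_n,W_n,\xi_n$ are associated with $\zeta_n$. By the choice of $k_1$, we can make $t_0$ exceed finitely many given controlled constants. The inductive hypothesis is
\[
\mathbf H_n:\qquad\|\zeta_i\|_\ell\le\rho\quad\text{and}\quad\|F_i\|_0\le t_i^{-1}\qquad\text{for }0\le i\le n .
\]
Clearly $\mathbf H_0$ holds.

\subsection{Proof of Theorem \ref{thm.NM}}
Assume $\mathbf H_n$. Put $a_0=2\ell+4$ and $k_*=15(a_0+1)(\ell+1)$. By \eqref{tame} and \eqref{smooth}, for $i\le n$,
\[
1+\|\zeta_{i+1}\|_{k+\ell}\le C_kt_i^{\ell+1}\big(1+\|\zeta_i\|_{k+\ell}\big),
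\]
with $C_k$ controlled. Since $t_{i+1}^{a_0}=t_i^{a_0+\ell+2}$, this means
\begin{equation}\label{growth}
t_{i+1}^{-a_0}\big(1+\|\zeta_{i+1}\|_{k+\ell}\big)\le\frac{C_k}{t_i}\;t_i^{-a_0}\big(1+\|\zeta_i\|_{k+\ell}\big).
\end{equation}
If $t_0\ge C_{k_*}$, it follows that $\|(F_i,W_i,\xi_i)\|_{k_*}\lesssim t_i^{a_0}$ for $i\le n$.

By interpolation, the bounds $\|Q\|_0\lesssim t^{-a}$ with $0\le a\le1$ and $\|Q\|_{k_*}\lesssim t^{a_0}$ imply $\|Q\|_{\ell+1}\lesssim t^{-a+1/15}$. Using this three times with \eqref{tame}, we get
\[
\|F_i\|_{\ell+1}\lesssim t_i^{-14/15},\qquad\|W_i\|_{\ell+1}\lesssim t_i^{-13/15},\qquad\|\xi_i\|_{\ell+1}\lesssim t_i^{-4/5}.
\]
Hence $\|\zeta_{n+1}\|_\ell\lesssim\sum_it_i^{-4/5}\lesssim t_0^{-4/5}$, and so $\|\zeta_{n+1}\|_\ell\le\rho$ for large $t_0$. By \eqref{quad} and \eqref{smooth},
\[
\|F_{n+1}\|_0\lesssim t_n^{-8/5}+t_n^{\ell+1-k_*+a_0}\lesssim t_n^{-1/10}\,t_{n+1}^{-1}.
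\]
For large $t_0$ this proves $\mathbf H_{n+1}$. The conditions imposed on $t_0$ involve finitely many controlled constants and do not depend on $n$. This fixes $k_1$.

For any fixed $k$ we have $C_k/t_i\le1$ for all large $i$. So \eqref{growth} shows that $t_i^{-a_0}\|\xi_i\|_k$ is bounded in $i$. Interpolating with $\|\xi_i\|_0\lesssim t_i^{-4/5}$, we see that $t_i^{1/2}\|\xi_i\|_k$ is bounded in $i$ for every $k$. Thus $\zeta_n$ converges in every norm $\|\cdot\|_k$ to some $\zeta\in\cZ$. The limit satisfies \eqref{ball}, $\cF(\zeta)=0$ and $\|\zeta\|_\ell\lesssim t_0^{-4/5}$. Admissibility was shown in Section \ref{sec.basic}, and strict stability in Theorem \ref{thm.lin}.\qed

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose a smooth orientation-preserving embedding $\Phi_0:\{r\le2\}\to\R^3$ with $\Phi_0(M)=\overline{\Omega_0}$. Set $Y_0=\Phi_0^{-1}\circ X_0$, and let $g$ be the pull-back of the Euclidean metric by $\Phi\circ\Phi_0$. Take $k_0=k_1+k_2+2$.

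For $\Phi=\mathrm{id}$ we have $\cF(0)=0$, and $Y_0^*g$ is strictly stable. Now let $\|\Phi-\mathrm{id}\|_{C^{k_0}}\le\delta$ with $\delta$ small. By \eqref{equiv} and \eqref{pert}, $Y_0^*g$ is strictly stable with a uniform constant. The quantity $\mathsf K_{k_1}$ stays bounded, and $\|\cF(0)\|_0\le C\|\Phi-\mathrm{id}\|_{C^{k_0}}$. Hence Theorem \ref{thm.NM} applies. The map $X=\Phi\circ\Phi_0\circ Y_\zeta$ is the required equilibrium, and the bound on $\zeta$ gives the convergence to $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{prop.app} with $n_0=3k_1+4$, and fix $\beta\le\beta_0$. The quantities $\kappa^{-1}$, $\|g^{-1}\|_{L^\infty}$ and $\|p\|_{C^{k_1}}$ are $O(\eps^{-2})$, and the other terms in $\mathsf K_{k_1}$ are bounded. For small $\eps$ we therefore have
\[
\mathsf K_{k_1}\le\eps^{-3},\qquad\|\cF(0)\|_0\le C\eps^{3k_1+1}\le\mathsf K_{k_1}^{-k_1}.
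\]
Theorem \ref{thm.NM} gives a strictly stable equilibrium in $\Omega_\eps$ with the prescribed profiles. Theorem \ref{thm1}, applied to this equilibrium, gives one in every nearby domain.
\end{proof}

\end{document}
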